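\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\slt}{\mathfrak{sl}_3}
\DeclareMathOperator{\Gr}{Grass}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
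\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Unordered points in the plane]{Kronecker modules and the rationality of the moduli spaces of unordered points in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the moduli space $\Sym^m(\PP^2)/\PGL_3(\CC)$ of $m$ unordered points in the plane is rational for every $m\ge 7$ (Theorem \ref{tMain}). The symmetric power is fibred equivariantly in twisted Grassmannians over a moduli space of Kronecker modules. A cancellation criterion (Proposition \ref{pCriterion}) then shows that the fibres absorb the variables needed to make the base rational.
\end{abstract}

\section{Introduction}

On the projective line, $m$ unordered points are the zeros of a binary form. Thus $\Sym^m(\PP^1)$ is a projective space on which $\PGL_2(\CC)$ acts linearly, and by the work of Katsylo and Bogomolov the quotient is rational for all $m$, see \cite{Ka84}, \cite{BK}.

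Now let $G:=\PGL_3(\CC)$ and $Y:=\Sym^m(\PP^2)$. The quotient $Y/G$ is the moduli space of $m$ unordered points, or lines, in the plane; see \cite{DO} for the classical theory. For ordered points rationality is obvious, since four of them can be put in standard position. This normal form is not compatible with permutations. Moreover, although $Y$ is rational \cite{Mat}, the action of $G$ on it is not given as a linear one. We know of the following results on $Y/G$.
\begin{itemize}
\item \emph{Small values of $m$.} For $m\le5$ the quotient has dimension at most two and is rational. For $m=6$ Dolgachev proved the rationality of its quotient by the association involution, see \cite{BV}. Katsylo \cite{Ka94} proved rationality for $m=7$; the proof is reproduced in \cite[\S 2.2.4]{Boe}.
\item \emph{Stable rationality.} This holds for all $m$. It follows from Koll\'ar's stable birational classification of the symmetric powers of Severi--Brauer varieties \cite{Kol}, applied to the generic Severi--Brauer surface.
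\end{itemize}
In this article we show that $Y/G$ is rational for every $m\ge7$ (Theorem \ref{tMain}). To our knowledge this was not known for any infinite set of values of $m$. The case $m=7$ is quoted from Katsylo, and $m=8$ is elementary. The method does not reach $m=6$, cf.\ Remark \ref{rSix}.

The general principle is that of the double bundle method \cite{BK}, used with Grassmannians as bases in \cite[\S5]{BvB}: one fibres the quotient over a stably rational base so that the fibres supply the missing variables. Here the fibres are twisted Grassmannians, and the base is a space of Kronecker modules whose dimension is not bounded. In section 2 we show that ten variables suffice once the Kronecker module carries a suitable framing. Section 3 determines when $G$ acts generically freely on the base. In section 4 we construct the fibrations from exceptional bundles, following Schofield \cite{Sch2}; compare also \cite{Hui} and \cite{CHW}. Section 5 treats the bases with non-trivial generic stabilizer, and section 6 completes the proof. For infinitely many $m$, among them the triangular numbers, the first construction gives no fibration at all. We then reinterpret the Kronecker module as a vector bundle of higher rank and resolve the dual of that bundle. No computer calculations are needed.

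\section{Twisted Grassmannians over spaces of Kronecker modules}

Fix $m\ge7$, so that $G$ acts generically freely on $Y$. Put $\Gamma:=\SL_3(\CC)$ and $U:=\CC^3$, and let $V(i,j)$ be the irreducible $\Gamma$-module with highest weight $(i,j)$. Quotients are taken birationally. The sign $\approx$ denotes $G$-equivariant birational equivalence, or birational equivalence over a specified field. The group $G$ acts trivially on affine spaces, and $\Af^*$ is an affine space of unspecified dimension.

If $G$ acts generically freely on $X$, descent identifies $G$-varieties over $X$, birationally, with varieties over $\CC(X)^G$. In particular, an equivariant vector bundle or affine bundle over $X$ is $\approx X\times\Af^*$ (the no-name lemma, \cite{BK}).

If $3\nmid m$, put $\Theta:=G$, with the action by translation, and $\tau:=8$. If $3\mid m$, put $\tau:=10$ and
\[
\Theta:=\{(x,y)\in\GL_3\times\GL_3 \mid xy=e^{2\pi i/3}yx\},
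\]
with the action by conjugation. In both cases the action is free and $\dim\Theta=\tau$. The quotient $\Theta/G$ is a point, or a torus with coordinates $x^3,y^3$. We call a $G$-variety $X$ \emph{$\Theta$-rational} if $(X\times\Theta)/G$ is rational over $\CC(\Theta)^G$.

\begin{lemma}\label{lCancel}
If $Y\approx X\times\Af^r$ with $r\ge\tau$ and $X$ is $\Theta$-rational, then $Y/G$ is rational.
\end{lemma}

\begin{proof}
The action on $X$ is generically free and defines a central simple algebra of degree $3$ over $\CC(X)^G$. We claim that $X\times\Theta\approx X\times\Af^\tau$.

Let $3\nmid m$. Over the purely transcendental extension $\CC(Y)^G$ the corresponding Severi--Brauer surface has a zero-cycle of degree $m$. So the algebra is split, and the claim follows.

Let $3\mid m$. In the twisted form of $\Theta$ the element $x$ runs over an open part of the quadric cone $\tr x=\tr x^2=0$. This cone is isotropic over a cubic extension, hence isotropic by Springer's theorem, hence rational. For given $x$, the element $y$ runs over an open part of a vector space. This proves the claim.

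Therefore $Y\approx X\times\Theta\times\Af^*\approx\Theta\times\Af^*$.
\end{proof}

Let $V$ be a $\Gamma$-module on which the centre acts by a non-trivial character. Its dimension $n$ is divisible by $3$. For vector spaces $A,B$ of dimensions $a,b$, the group $H:=\GL(A)\times\GL(B)\times\Gamma$ acts on the space $R:=\Hom(A,B\otimes V)$ of Kronecker modules. Suppose that
\[
q=q(a,b):=nab-a^2-b^2>0 .
\]
Then a general module has only scalar endomorphisms \cite{Kac}, and
\[
N=N(V;a,b):=R/(\GL(A)\times\GL(B))
\]
is a $G$-variety of dimension $q+1$. We write $N_n(a,b)$ when $V$ is understood.

Transposition replaces $(A,B)$ by $(B^\vee,A^\vee)$. Reflection replaces $B$ by the kernel of $A\otimes V^\vee\to B$. They give
\[
N(V;a,b)\approx N(V;b,a),\qquad N(V;a,b)\approx N(V^\vee;a,na-b).
\]
By these operations we can make $(a,b)$ \emph{reduced}, that is, $a\le b\le na/2$. This does not increase $\max(a,b)$.

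By a \emph{bundle} on $N$ we mean an $H$-linearized vector bundle on an open subset of $R$ on which the kernel $Z\simeq\CC^*\times\mu_3$ of the action on $R$ acts by a character, called its \emph{type}. Examples are $A$, $B$ and $V$; note that $A$ and $B\otimes V$ have the same type. A bundle $\cH$ is \emph{admissible} if $\cH$ or $\cH^\vee$ has the type of $A\otimes V$. This notion is preserved by transposition and reflection.

For any bundle $\cH$, the Grassmannian $\Gr(k,\cH)$ descends to a $G$-variety over $N$. Let $F$ be the field $\CC(N\times\Theta)^G$, or the field $\CC(N)^G$ if the action on $N$ is generically free. Then $\End\cH$ descends to a central simple algebra over $F$, and $\Gr(k,\cH)$ to its $k$-th generalized Severi--Brauer variety. The Brauer class $[\cH]$ depends only on the type, and does so additively. Its index divides the rank of every bundle of that type. For a Brauer class $\beta$ we let $\SB(\beta)$ be the Severi--Brauer variety of the division algebra in $\beta$.

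\begin{lemma}\label{lFlorence}
Let $\cH$ have rank $K$, let $D$ be the division algebra in $[\cH]$, of degree $e$, and let $0<k<K$. Then over $F$
\[
\Gr(k,\cH)\approx\SB(\gcd(k,e),D)\times\Af^* .
\]
In particular $\SB(\beta)\approx\SB(-\beta)$.
\end{lemma}

\begin{proof}
Generically $\cH=\mathcal S^j$ with $\rk\mathcal S=e$. Suppose $j\ge2$. If $k\le(j-1)e$, project subspaces to $\mathcal S^{j-1}$; otherwise intersect them with $\mathcal S^{j-1}$. This makes $\Gr(k,\cH)$ birationally a vector bundle over $\Gr(k,\mathcal S^{j-1})$, resp.\ $\Gr(k-e,\mathcal S^{j-1})$. So we may assume $j=1$, where the assertion is Florence's theorem \cite{Flo}. For the last statement take $k=e-1$.
\end{proof}

A \emph{Grassmann model} of $Y$ is an equivalence $Y\approx\Gr(k,\cH)$ over some $N(V;a,b)$ in which $\cH$ is admissible, its rank $K$ is divisible by $3$ and by $g:=\gcd(a,b)$, and $0<k<K$, $\gcd(g,k)=1$. We put $f:=k(K-k)$. We may always replace $(k,\cH)$ by $(K-k,\cH^\vee)$. Since $2m=q+1+f\equiv1-a^2-b^2-k^2 \pmod 3$,
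\begin{equation}\label{eMod}
3\mid m\iff\text{exactly one of $a,b,k$ is prime to $3$.}
\end{equation}

To any triple $(a,b,k)$ with $\gcd(a,b,k)=1$ and (\ref{eMod}) we attach a class $\beta$ and a number $M$.
\begin{itemize}
\item If $3\nmid m$, put $\beta:=[A\otimes V]$ and $M:=\max(a,b)$.
\item If $3\mid m$, let $\cW$ be $A$, $B$ or $A\otimes V$ according as $a$, $b$ or $k$ is prime to $3$, and put $\beta:=[\cW]$. Choose $W_A,W_B\in\{\CC,U,U^\vee\}$ such that $\Hom(W_A,A)$ and $\Hom(W_B,B)$ have the type of $\cW$. Their dimensions satisfy $w_A\mid a$ and $w_B\mid b$. Put $M:=\max(w_Aa,w_Bb)$.
\end{itemize}

\begin{lemma}\label{lToSB}
For such a triple, the index of $\beta$ is at most $M$. If $\cH$ is admissible of rank $K>k>0$ and $f=k(K-k)\ge M-1$, then $\Gr(k,\cH)\approx\SB(\beta)\times\Af^*$ over $F$.
\end{lemma}

\begin{proof}
The index $e$ of $[\cH]=\pm[A\otimes V]$ divides $3g$.

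Let $3\nmid m$. If $3\nmid ab$, the $3$-torsion class $[V]=[A]-[B]$ vanishes, so $e\mid g$. Otherwise $3\nmid k$, and $3g$ divides $a$ or $b$. In both cases $e\le M$ and $\gcd(k,e)=1$, so Lemma \ref{lFlorence} applies.

Let $3\mid m$. The index of $\beta$ divides $w_Aa\le M$. If $3\nmid k$ we conclude as before. Otherwise, say, $3\nmid a$ and $3\mid b$. The index $e'$ of $\beta=[A]$ divides $g$, and $[\cH]=\pm(\beta+[V])$. If $[V]=0$ we are done, so let $e=3e'$. Then $\Gr(k,\cH)\approx X\times\Af^*$ with $X=\SB(3,D)$ of dimension $9(e'-1)$. Over an extension of $F$, the variety $X$ has a point exactly when $\beta$ splits, and then it is rational. Hence
\[
X\times\Af^{e'-1}\approx X\times\SB(\beta)\approx\SB(\beta)\times\Af^*,
\]
and it suffices to show that $f\ge10(e'-1)$. We have $f\ge M-1\ge9e'-1$, which excludes the case $K=e$, $k\in\{3,e-3\}$. So either $K\ge2e$ and $f\ge3(2e-3)$, or $e\ge12$ and $f\ge6(e-6)$. Both bounds suffice.
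\end{proof}

The next lemma is an equivariant variant of the reduction step of \cite{KS} and \cite{Sch1}. It removes only simple modules, and these carry an action of $\Gamma$.

\begin{lemma}\label{lPeel}
Let $X$ be a $G$-variety over $N$ with $\dim X-\dim N\ge M-1$. Suppose that $(X\times\Theta)/G\approx\SB(\beta)\times\Af^*$ over $\CC(N\times\Theta)^G$. Then $X$ is $\Theta$-rational.
\end{lemma}

\begin{proof}
If $3\nmid m$, then $\Theta=G$ and the assertion does not involve the group action. In this case we forget $\Gamma$ and put $W_A=W_B=\CC$. In both cases we use only that $\Hom(W_A,A)$ and $\Hom(W_B,B)$ have the same type, with class $\pm\beta$, that $w_A\mid a$ and $w_B\mid b$, and that $M=\max(w_Aa,w_Bb)$.

We argue by induction on $a+b$. Since $3\mid n$, these conditions survive transposition and reflection, so we may assume that $(a,b)$ is reduced. Write $W=W_B$ and $w=w_B$. As $wb\le M$, Lemma \ref{lFlorence} allows us to take $X=\PP(\Hom(W,B))\times\Af^*$. The first factor is the quotient, by $\GL(A)\times\GL(B)$, of the space of pairs $(\varphi,\iota)$ with $\varphi\in R$ and $\iota\colon W\hookrightarrow B$.

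If $b=w$, this quotient is $\Gr(a,W\otimes V)$. Over $\CC(\Theta)^G$ the class of $W\otimes V$ is that of $W_A$, whose index divides $a$. So this Grassmannian is rational by Lemma \ref{lFlorence}.

If $b\ge2w$, then $a/2\le b-w\le na/2$, so $q(a,b-w)>0$. Put $\bar B=B/\iota(W)$. The pair $(\varphi,\iota)$ is given by a module $A\to\bar B\otimes V$ together with a map $A\to W\otimes V$, the latter taken modulo $\Hom(\bar B,W)$. Thus
\begin{equation}\label{ePeel}
\PP(\Hom(W,B))\approx\PP(\cH'),\qquad \cH':=W\otimes\bigl((A^\vee\otimes V)/\bar B^\vee\bigr),
\end{equation}
where $\cH'$ is a bundle on $N(V;a,b-w)$ whose type is inverse to that of $\Hom(W,\bar B)$. The dimension of the base has dropped by $w(na-2b+w)>0$, and $M$ has not increased. The induction hypothesis applies.
\end{proof}

\begin{proposition}\label{pCriterion}
The quotient $Y/G$ is rational in each of the following cases.
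\begin{enumerate}
\item[(a)] $Y$ has a Grassmann model such that $G$ acts generically freely on $N$ and $f\ge M-1+\tau$. This inequality holds if $f\ge3\max(a,b)+9$, or if $3\nmid m$ and $f\ge\max(a,b)+7$.
\item[(b)] $Y$ has a Grassmann model, and there is an exact sequence of bundles $0\to\cH_2\to\cH\to\cH_1\to0$, of ranks $K_2,K,K_1$, such that $kK_2\ge\tau$, $K_1>k$, $k(K_1-k)\ge M-1$, and $G$ acts generically freely on $\Gr(k,\cH_1)$.
\item[(c)] $Y\approx N(V;a,b)\times\Af^r$ with $\gcd(a,b)=1$, $3\mid r$ and $r\ge3\max(a,b)+9$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Lemmas \ref{lPeel} and \ref{lCancel} to a suitable $X$.

(a) By Lemma \ref{lToSB} over $\CC(N)^G$ we have $Y\approx X\times\Af^{f-M+1}$, where $X$ corresponds to a variety $\SB(\beta)\times\Af^*$ of dimension $M-1$.

(b) Take $X=\Gr(k,\cH_1)$. Then $Y$ is birationally an affine bundle of rank $kK_2$ over $X$, and Lemma \ref{lToSB} applies to $\cH_1$ over $\CC(N\times\Theta)^G$.

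(c) The triple $(a,b,0)$ satisfies (\ref{eMod}), and $\beta=0$ because $a$ and $b$ are coprime. Take $X=N\times\Af^{M-1}$.
\end{proof}

\section{Generic stabilizers}

For a projective representation of a group $S$, let $\nu$ be the minimum of $\rk(\gamma-\lambda)$ over all $\gamma\in S\setminus\{1\}$ and $\lambda\in\CC$. On passing to the quotient by a submodule of dimension $K_2$, it drops by at most $K_2$.

\begin{lemma}\label{lFixed}
If the representation has dimension $K$ and $\min(k\nu,K-k)>\dim S$, then $S$ acts generically freely on $\Gr(k,\CC^K)$. For $S=G$ it suffices that the minimum exceeds $6$.
\end{lemma}

\begin{proof}
Let $\gamma\ne1$. The $k$-planes contained in an eigenspace of $\gamma$ have codimension at least $k\nu$. In any other $\gamma$-stable plane, a general vector $v$ is independent of $\gamma v$. Counting pairs consisting of the plane and $[v]$ shows that these planes have codimension at least $K-k$. This gives the first assertion. A non-trivial algebraic subgroup of $G$ contains a non-trivial element which is unipotent or of finite order. Such elements form countably many conjugacy classes, of dimension at most $6$.
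\end{proof}

Let $V$ be as in section 2. For every root, a weight basis of $V$ contains at least $n/3$ disjoint pairs whose weights differ by that root. Indeed, the restriction of $V(i,j)$ to the corresponding $\SL_2$ is the sum of the $S^{i'+j'}$ with $0\le i'\le i$ and $0\le j'\le j$. Of these, $\lceil(i+1)(j+1)/2\rceil\le\frac13\dim V(i,j)$ have odd dimension. It follows that
\begin{equation}\label{eNu}
\nu(V)\ge n/3 .
\end{equation}
For semisimple elements this is clear. For unipotent elements it follows by specializing to a transvection, and in general by the Jordan decomposition.

\begin{proposition}\label{pFree}
Suppose that $n\ge21$, or that $V$ is one of $U$, $S^2U$, $V(2,1)$ and their duals. If $q\ge10$, then $G$ acts generically freely on $N(V;a,b)$.
\end{proposition}

\begin{proof}
Let $(a,b)$ be reduced. The form $q$ has signature $(1,1)$, and pairing with $(a,b)$ is non-decreasing in both variables. So the reversed Cauchy--Schwarz inequality gives
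\begin{equation}\label{eBox}
q(x,y)\le q(a,b)\quad\text{for } 0\le x\le a,\ 0\le y\le b .
\end{equation}
In particular $q\ge a^2(n-2)$.

If $a=1$, then $n\ge15$ and $N=\Gr(b,V)$. Lemma \ref{lFixed} and (\ref{eNu}) apply unless $n=15$ and $b=1$. In that case $N\approx\PP(H^0(T_{\PP^2}(1)))\approx\Sym^7(\PP^2)$, where the action is generically free. From now on let $a\ge2$. If $n=3$, then $q\ge10$ forces $ab\ge12$.

We first show that the generic stabilizer in $G$ is finite, by the argument of \cite{AVE}. If not, there is a cocharacter or a nilpotent element $\xi$ of $H$, with non-trivial component in $\Gamma$, such that $H\cdot R^\xi$ is dense in $R$. Let $h=(h_A,h_B,h_\Gamma)$ be the differential of the cocharacter, resp.\ the semisimple element of an $\mathfrak{sl}_2$-triple containing $\xi$. Grade $R$ and $\mathfrak h=\mathrm{Lie}\,H$ by $h$. Then $\mathfrak h\varphi+R_{\ge0}=R$ for some $\varphi\in R_{\ge0}$. Hence $\dim R_{\le-j}\le\dim\mathfrak h_{\le-j}$ for all $j>0$. The same holds for $-h$, so $\tr_R(h^2)\le\tr_{\mathfrak h}(h^2)$. But, with $h_A^0,h_B^0$ the traceless parts,
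\[
\tr_R(h^2)-\tr_{\mathfrak h}(h^2)\ge(nb-2a)\tr(h_A^0)^2+(na-2b)\tr(h_B^0)^2+(ab\ell-6)\tr h_\Gamma^2 .
\]
Here $\ell$ is the Dynkin index of $V$. It is $1$ for $n=3$, it is $5$ for $n=6$, and it is at least $n/3$ in general. So the right-hand side is positive, a contradiction.

Now suppose that a general point of $N$ is fixed by a non-central $\gamma\in\Gamma$ of finite order. Then $\gamma$ acts trivially on the normal space to the orbit. Lift $\gamma$ to an element of finite order in the stabilizer in $H$. Let $x,y,z$ be its traces on $A,B,V$, and put $t=|\tr\gamma|<3$. The tangent space to $N$ is $R-\End A-\End B+\CC$ as a virtual module. Comparing traces gives
\[
\bar xyz-|x|^2-|y|^2=q-9+t^2 .
\]
The maximum of $\zeta|x||y|-|x|^2-|y|^2$ over $|x|\le a$, $|y|\le b$ is a convex function of $\zeta\ge 0$. It vanishes for $\zeta\le2$, and equals $q$ for $\zeta=n$ by (\ref{eBox}). Since $q>9$, we obtain $|z|>2$ and
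\begin{equation}\label{eTrace}
9-t^2\ge q\,\frac{n-|z|}{n-2}.
\end{equation}
For $n=3$ this says $3+t\ge q$, which is false. For $n>3$ the right-hand side is at least $4(n-|z|)$. If $n=6$, then $|z|\le(t^2+3)/2$, which contradicts (\ref{eTrace}). If $n\ge15$, let $\sigma>0$ be the largest of the numbers $|\gamma_i-\gamma_j|^2$ formed from the eigenvalues of $\gamma$. Their sum over $i<j$ is $9-t^2$, so $9-t^2\le3\sigma$. At least five disjoint pairs of weights each contribute $\sqrt{4-\sigma}\le2-\sigma/4$ to $|z|$. Thus $4(n-|z|)\ge5\sigma$, which contradicts (\ref{eTrace}) again.
\end{proof}

The reduced pairs with $0<q\le9$ are $(1,1)$, $(2,2)$, $(2,3)$, $(3,3)$ for $n=3$, with $q=1,4,5,9$, and $(1,1)$, $(1,2)$, $(1,3)$ for $n=6$. There are none for $n\ge15$.

\section{Presentations by exceptional bundles}

A \emph{triad} $(E_1,E_2,E_3)$ is an exceptional collection on $\PP^2$ obtained from three consecutive line bundles by mutations. We use the following facts from \cite{GR} and \cite{Dre}.
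\begin{itemize}
\item The $E_i$ are simple bundles whose classes form a basis of $K_0(\PP^2)$. All higher Ext groups between them vanish, and $\Hom(E_j,E_i)=0$ for $j>i$.
\item The ranks satisfy $r_1^2+r_2^2+r_3^2=3r_1r_2r_3$. Moreover $\dim\Hom(E_1,E_2)=3r_3$ and $\dim\Hom(E_2,E_3)=3r_1$.
\item The mutations of an adjacent pair $(F_0,F_1)$ form a sequence of bundles $(F_j)_{j\in\ZZ}$. Coevaluation and evaluation give exact sequences $0\to F_{j-1}\to F_j\otimes V_j\to F_{j+1}\to0$, where $V_j$ is $V=\Hom(F_0,F_1)$ or its dual. Every pair $(F_j,F_{j+1})$ can replace $(F_0,F_1)$ in the triad.
\end{itemize}
By induction the $E_i$ are $\Gamma$-linearized, with three different central characters. So $V$ is a module as in section 2, and $n=3\rho$, where $\rho$ is the rank of the third bundle. The pair $(E_1,E_3)$ is adjacent in a mutated triad.

Maps $F_0^a\to F_1^b$ are Kronecker modules. Suppose $q(a,b)>0$. Then the cone of a general map is also the cone of a general map $F_j^{a'}\to F_{j+1}^{b'}$, for every $j$, where $(a',b')$ is obtained by transpositions and reflections. If $q(a,b)<0$, then by \cite{Kac} the general cone is of one of the forms
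\[
F_j^{a'}\oplus F_{j+1}^{b'}\ \ (j\ge1,\ a'+b'\le b),\qquad (F_j^{a'}\oplus F_{j+1}^{b'})[1]\ \ (j\le-1,\ a'+b'\le a).
\]

For $x,y,z\ge0$ we consider maps $\cA\to\cB$ of two kinds:
\[
(-x,y,z)\colon\ E_1^x\to E_2^y\oplus E_3^z,\qquad\qquad(-x,-y,z)\colon\ E_1^x\oplus E_2^y\to E_3^z .
\]
Morphisms between their cones are just morphisms of complexes. We call such a vector a \emph{presentation} of $Y$ if it is primitive, the general cone $\cM$ is simple, and $Y\approx\Hom(\cA,\cB)/(\Aut\cA\times\Aut\cB)$. The group $G$ acts on this quotient through its action on isomorphism classes of cones. So two families with the same general members have equivalent quotients.

For the first kind, the \emph{Kronecker part} is $E_1^x\to E_2^y$, with cone $\cM'$, and we put $E=E_3$, $k=z$, $\cH=\Ext^1(\cM',E)$. For the second kind it is $E_2^y\to E_3^z$, and we put $E=E_1$, $k=x$, $\cH=\Hom(E,\cM')$.

\begin{proposition}\label{pStep}
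Suppose that $Y$ has a presentation.
\begin{enumerate}
\item If $xyz=0$, then $Y\approx N(V;a,b)$ with $\gcd(a,b)=1$ and $V=\Hom(F_0,F_1)$ for an adjacent pair.
\item If $xyz\neq0$ and the Kronecker part has $q>0$, then $Y\approx\Gr(k,\cH)$ over the corresponding $N$. The rank $K$ of $\cH$ is
\[
x\hom(E_1,E_3)-y\hom(E_2,E_3),\quad\text{resp.}\quad z\hom(E_1,E_3)-y\hom(E_1,E_2).
\]
If $k<K$, this is a Grassmann model.
\item Otherwise, decomposing $\cM'$ gives a presentation of the other kind, with the same cones and smaller $x+y+z$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) is clear. For the rest we treat the first kind, the second being dual. The cone $\cM$ is an extension of $\cM'$ by $E^k$. It is given by a map $\CC^k\to\cH$, where $\cH$ is the cokernel of $\Hom(E_2^y,E)\to\Hom(E_1^x,E)$. Both of these maps are injective: a kernel of the first would split off $E$ from $\cM$, and a kernel of the second would give a nilpotent endomorphism of $\cM$. If $q>0$, then $\Aut\cM'=\CC^*$ and (2) follows. The bundle $\cH$ is admissible because $\Hom(E_1,E_3)$ has the central character of $V\otimes V$.

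If $q<0$, then $\cM'$ is not a sum of bundles $F_j$, since $\cH\ne0$. So $\cM'=(F_j^{x'}\oplus F_{j+1}^{y'})[1]$ with $x'+y'\le x$. The extensions are then the cones of maps $F_j^{x'}\oplus F_{j+1}^{y'}\to E^k$.
\end{proof}

Presentations to start with are provided by the following form of Gaeta's resolution.

\begin{lemma}\label{lGaeta}
Let $Y$ be equivariantly birational to the space of isomorphism classes in a complete irreducible family of simple torsion free sheaves $\mathcal F$ with primitive class. Put $\chi_j=\chi(\mathcal F(j))$ and suppose $\chi_{j-1}\le0\le\chi_j$. Then
\[
(\chi_{j-1},\ \chi_{j+1}-3\chi_j,\ \chi_j)
\]
is a presentation of $Y$ for the triad $(\cO,\cO(1),\cO(2))$, with general cone $\mathcal F(j+2)$.
\end{lemma}

\begin{proof}
The vector is the class of $\mathcal F(j+2)$. Since $\cA^\vee\otimes\cB$ is globally generated, a general map $\cA\to\cB$ is injective with torsion free cokernel $\mathcal G$. The cohomology of line bundles shows that these cokernels form a complete family and that $\Ext^2(\mathcal G,\mathcal G(-1))=0$. The latter condition also holds for a simple torsion free sheaf, by Serre duality. Torsion free sheaves of a given class satisfying this condition form an irreducible stack \cite{HL}. So the two families have the same general members.
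\end{proof}

Finally we need to know that $V$ is reducible when $\rho$ is large. The Markov numbers are $1,2,5,13,29,34,89,\dots$

\begin{lemma}\label{lMarkov}
Let $V=\Hom(F_0,F_1)$ for an adjacent pair, and $n=3\rho$.
\begin{enumerate}
\item If $\rho=1$, $2$ or $5$, then up to a twist the sequence $(F_j)$ contains the pair $(\cO,\cO(1))$, resp.\ $(\cO,\cO(2))$, resp.\ one of $(\cO,T_{\PP^2}(1))$ and $(\Omega(-1),\cO)$. Up to duality, $V$ is $U$, $S^2U$, resp.\ $V(2,1)$.
\item If $\rho\ge13$, then $V=V_1\oplus V_2$ with $12\le\dim V_2<n/2-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the pair in its sequence so that the sum of its ranks $r,r'$ is minimal. By Markov descent, either $r=r'=\rho=1$, or $\rho>\max(r,r')\ge3rr'-\rho$. Exceptional bundles of rank at most two are line bundles or twists of $T_{\PP^2}$, and (1) follows.

Let $\rho>1$, so that $\rho\ge2rr'$. Mutating the third bundle gives a triad $(F_0,E',F_1)$. Apply $\Hom(F_0,-)$ to the mutation sequence of $(E',F_1)$. This shows that $V$ is a quotient of $\Hom(F_0,E')\otimes\Hom(E',F_1)$, whose factors have dimensions $3r'$ and $3r$. By induction, $V$ is a summand of a tensor product of $h$ factors $U$ or $U^\vee$, where $2^h\le2\rho$. For $\rho=13,29,34$ the induction gives $h=4,5,5$.

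The irreducible summands of $V$ therefore have dimension at most $(h/2+1)^3$. For $\rho\ge29$ they have dimension less than $n/2-1$. For $h\le6$ one checks this directly, and for $h\ge7$ one uses $n\ge3\cdot2^{h-1}$. Take for $V_2$ a summand of dimension at least $12$ if there is one, and otherwise a sum of summands of total dimension between $12$ and $22$. For $\rho=13$ the summands have dimensions $3$, $6$, $15$ or $24$, with sum $39$. So some of them add up to $12$ or $15$.
\end{proof}

\section{Bases with non-trivial stabilizer}

In this section we prove that $Y/G$ is rational for those Grassmann models with $q\le9$ that will occur. Let $S\subset G$ be the stabilizer of a general point of $N$, and $\tilde S\subset H$ the stabilizer of a module representing it. If $G$ has a dense orbit in $N$, bundles are the same as $\tilde S$-modules. In general, equivariant rational maps between two bundles form a vector space over $\CC(N)^G$ which specializes onto the $\tilde S$-maps between general fibres. So injections and isomorphisms can be constructed on general fibres.

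We mostly use Proposition \ref{pCriterion}(b) with the reduced pair, so that $M\le9$, and check freeness by Lemma \ref{lFixed}. The inequality $k(K_1-k)\ge M-1$ will be evident from the numbers given.

For $n=3$, the \emph{standard bundle} on $N_3(u,v)$, $u\le v$, is
\[
\cH=(B\otimes S^2V)/(A\otimes V),\qquad K=6v-3u .
\]
It satisfies
\begin{equation}\label{eStandard}
\nu(\cH)\ge2(v-u).
\end{equation}
Indeed, for $\gamma\in\tilde S$ choose a $\gamma$-stable complete flag in $B$. The sheaf $\mathrm{coker}(A\otimes\cO(-1)\to B\otimes\cO)$ has rank at least $v-u$. So at least $v-u$ steps of the flag increase the rank of the subsheaf they generate. Each of these steps contributes a subquotient $S^2V$ to $\cH$, and (\ref{eNu}) applies.

\begin{lemma}\label{lq1}
$Y/G$ is rational if $\cH$ is standard, $q=1$ and $k=v-u\pm1$.
\end{lemma}

\begin{proof}
Here $S$ is a maximal parabolic subgroup, of dimension $6$, and $\tau=8$. The pair $(u,v)$ is $(a_j,a_{j+1})$, where $a_0,a_1,a_2,\ldots=1,1,2,5,13,\dots$. As $m\ge7$, we have $j\ge1$.

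If $j=1$, then $k=2$, $m=8$, and $\cH$ is the space of cubics through a point $p$. Taking polars with respect to $p$ makes $\Gr(2,\cH)$ birationally an affine bundle over the space of pencils of conics through $p$. There $S$ has a dense orbit, with stabilizer $\mathfrak S_3$. So $Y/G$ is the quotient of a faithful representation of $\mathfrak S_3$. Such a representation contains the reflection representation, and the quotient is rational by the no-name lemma.

If $j=2$, then $k=2$ or $4$, and $K=24$. The group $S$ fixes a line $\CC x\subset V$. With $W=V/\CC x$ we have, up to characters, $A=W$ and $B=(W\otimes V^\vee)/\CC$. So $B$ is an extension of $W$ by $S^2W$. Let $\cH_1$ be the quotient of $\cH$ by the image of $B\otimes xV$. It is an extension of $W\otimes S^2W$ by $S^4W$, so $K_1=11$ and $K_2=13$. Consider $\gamma\neq 1$ in $S$.
\begin{itemize}
\item If $\gamma$ is not scalar on $W$, the two pieces contribute at least $3+2$ to $\rk(\gamma-\lambda)$.
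\item If $\gamma$ is scalar on $W$ and semisimple, it acts on the two pieces by different scalars.
\item Otherwise $\gamma$ is unipotent, and $\gamma-1$ is the map $W\otimes S^2W\to S^4W$ given by multiplication by a linear form. It has rank $4$.
\end{itemize}
Thus $\nu(\cH_1)\ge4$, and $\min(k\nu,K_1-k)\ge7$.

Let $j\ge3$, so that $k\ge7$. Each reflection raises the highest weight for the subgroup $\SL_2\subset S$ by at most one. So the composition factors of $\cH$ have dimension at most $j+3$, and there is a submodule with $2\le K_2\le j+4$. Since $v-u\ge j+5$, (\ref{eStandard}) gives $\nu(\cH_1)\ge1$. Finally $K_1-k\ge5v-2u-1-(j+4)>6$.
\end{proof}

\begin{lemma}\label{lq4}
$Y/G$ is rational if $\cH$ is standard, $q=4$ and $k=v-u\pm1$.
\end{lemma}

\begin{proof}
Here $S=\PGL_2$, $V=S^2\CC^2$ and $\tau=8$. We have $(u,v)=(2a_j,2a_{j+1})$, with $j\ge1$ because $m\ge7$. For $j=0$ both $A$ and $B$ are $\CC^2$. By reflection, $B$ has highest weight $2j+1$, and all irreducible summands of $\cH$ have even dimension. Let $\cH_2$ be the summand of highest weight, so that $K_2=2j+6\ge8$. From $u\le v/2$ and $v\ge2j+2$ we get $K_1-k\ge6j+1$. As all summands have even dimension, $\nu(\cH_1)\ge K_1/2>3$.
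\end{proof}

\begin{lemma}\label{lq5}
$Y/G$ is rational if $\cH$ is standard, $q=5$, and either $(u,v)=(2,3)$ and $k\in\{2,6\}$, or $(u,v)\ne(2,3)$ and $3\le k\le K-3$.
\end{lemma}

\begin{proof}
Here $N\approx\Sym^3(\PP^2)$, and $S$ is the normalizer of a maximal torus. The irreducible $\tilde S$-modules have dimension at most $6$.

If $(u,v)\ne(2,3)$, then $v-u\ge4$ and $K\ge33$. After dualizing we may assume $k\le K/2$. Choose a summand with $4\le K_2\le6$. Then $\nu(\cH_1)\ge2$ by (\ref{eStandard}), and $K_1-k>10$.

If $(u,v)=(2,3)$, then $\cH$ is the space of quartics through the three coordinate points. It is the sum of the spans of the orbits of $x_1^3x_2$, $x_1^2x_2^2$ and $x_1^2x_2x_3$. These have dimensions $6,3,3$, and $S$ acts faithfully on the projectivization of the last one. For $k=6$ let $\cH_2$ be the second summand; then $\nu(\cH_1)\ge1$ and $K_1-k=3$. For $k=2$ we have $m=13$, and we let $\cH_2$ be the first summand. The only elements of $S$ which are scalar on the second summand are the $2$-torsion points of the torus. Those of order $2$ have $\rk(\gamma-\lambda)\ge2$ on $\cH_1$. So $\nu(\cH_1)\ge2$ and $K_1-k=4$.
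\end{proof}

\begin{lemma}\label{lq9}
Let $n=3$ and $q=9$. Then $Y/G$ is rational if $\cH$ is standard, and also if $\cH$ is the bundle $\cH'$ of (\ref{ePeel}) on $N_3(6,3)$ with $W=V$.
\end{lemma}

\begin{proof}
A general point of $N_3(3,3)$ is a smooth cubic with a general line bundle of degree $0$. So $S\simeq(\ZZ/3)^2$ is the group of translations of the cubic. Its non-trivial elements lift to elements of $\Gamma$ which are conjugate to their multiples by cube roots of unity. These have trace zero on every $\Gamma$-module with non-trivial central character. By the formula defining $\cH$, its character on $\tilde S$ therefore vanishes outside $Z$.

Pass to the reduced pair $(3,3)$, and assume $k\le K/2$. After a transposition, $\cH$ has the type of $A\otimes V$. Comparing characters gives $\cH\simeq(A\otimes V)^{K/9}$. The group $S$ acts faithfully on $\PP(A\otimes V)$. If $K\ge27$, take $K_2=18$ for $k=1$ and $K_2=9$ for $k\ge2$.

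The only other value is $K=9$. Then $k=1$, $2$ or $4$, and $Y$ is the quotient by $\GL(A)$ of the space of pairs of subspaces
\[
C\subset A\otimes V,\qquad B^\vee\subset A^\vee\otimes V,\qquad \dim C=k,\quad\dim B=3 .
\]
We now regard $C$ as the Kronecker module.

For $k=4$ we obtain a Grassmann model $\Gr(3,A^\vee\otimes V)$ over $N_3(4,3)$. Here $q=11$, $M=9$ and $f=18$, so Proposition \ref{pCriterion}(a) applies.

For $k=2$, the subspace $C$ is the Hilbert--Burch matrix of three points. As a module over their stabilizer, $A^\vee$ is $V$ up to a character. Now
\[
\Gr(3,V\otimes V)\approx\Hom(\Lambda^2V,S^2V)=\slt\oplus S^3V .
\]
Hence $Y\approx N_3(2,3)\times(\slt\oplus S^3V)\approx X\times\Af^{10}$ with $X=N_3(2,3)\times\slt$, on which $G$ acts generically freely. Lemma \ref{lPeel} applies to $X$ with $\beta=0$ and $M=9$. We conclude by Lemma \ref{lCancel}.

For $k=1$, the line $C$ identifies $A^\vee$ with $V$, so $Y\approx\slt\oplus S^3V$. Let $\mathfrak t$ be a Cartan subalgebra and $S'$ its normalizer. Then $\slt\approx G\times^{S'}\mathfrak t$. As $S'$-modules, $S^3V$ and $\slt$ both contain the sum $\mathfrak r$ of the root spaces, and $S'$ acts generically freely on $\mathfrak t\oplus\mathfrak r$. The no-name lemma gives $Y\approx(\slt\oplus\slt)\times\Af^2$. The quotient is rational by Formanek's theorem \cite{For}.
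\end{proof}

\begin{lemma}\label{ln6}
$Y/G$ is rational for the following Grassmann models with $n=6$.
\begin{enumerate}
\item The reduced pair is $(1,2)$, and $K\ge27$, $K-k\ge26$.
\item The pair is $(3,1)$, $k=9$, and $\cH=(A^\vee\otimes V_{15})/(B^\vee\otimes V_3)$, where $V_{15}$ and $V_3$ are irreducible $\Gamma$-modules of dimensions $15$ and $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The base is the space of pencils of conics, so $S=\mathfrak S_4$ and $\tau=8$. Irreducible $\tilde S$-modules have dimension at most $4$. Since $G$ acts generically freely on $Y$, the Klein four-group acts non-trivially on the projectivization of a sum of at most two irreducible summands of $\cH$. Then $S$ acts faithfully on it. In a complement we choose $\cH_2$ with $8\le K_2\le11$.

(2) A general net of conics is the polar net of a unique smooth cubic, so $S=(\ZZ/3)^2\rtimes\ZZ/2$. The bundle $\cW=B^\vee\otimes V_3$ has the type of $\cH$, and it is irreducible under the preimage of $(\ZZ/3)^2$. The irreducible $\tilde S$-modules of this type are $\cW$ and $\cW\otimes\mathrm{sgn}$. As $K=42$, we have $\cH=\cW^i\oplus(\cW\otimes\mathrm{sgn})^{14-i}$. An involution in $\Gamma$ has trace $-1$ on both $V_3$ and $V_{15}$, so $|2i-14|\le4$. Thus we can take $\cH_2=\cW$, and $S$ acts faithfully on $\PP(\cH_1)$.
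\end{proof}

\section{The rationality theorem}

Apply Lemma \ref{lGaeta} to the ideal sheaves $I$ of $m$ general points, and repeat Proposition \ref{pStep}(3) as long as possible. We twist the triads so that the cone is $I$ itself. The process ends in case (1) or in case (2) of Proposition \ref{pStep}. We begin with the latter.

\begin{proposition}\label{pCaseTwo}
If the process ends in case (2), then $Y/G$ is rational.
\end{proposition}

\begin{proof}
First we show that $k<K$. For the first kind, $K-k=\dim\Ext^1(I,E)$. If this were zero, the coevaluation map $\cA\to E\otimes\Hom(\cA,E)^\vee$ would factor through $\cB$. That map is injective on all fibres, so $I$ would be locally free. For the second kind, $K-k=\dim\Hom(E,I)$. This is positive because $\cB$ is a quotient of a sum of copies of $E$. So we have a Grassmann model. Let $\rho=\rk E$.

\emph{The case $\rho\ge2$.} Let $(a,b)$ be reduced. Let $-\mu$ be the slope of $E$, and $\Delta\ge0$ its discriminant. For both kinds, $\chi(E,I)>0$ and $K=\chi(E,I)-\chi(I,E)$. By Riemann--Roch,
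\[
\chi(E,I)=\rho\Bigl(\tfrac{(\mu+1)(\mu+2)}2-\Delta-m\Bigr),\qquad K=3\rho\mu .
\]
Hence $\mu>0$ and $f\ge K-1\ge6\mu-1$, and so
\[
q=2m-1-f<(\mu-1)(\mu-2)<(\mu-\tfrac32)^2 .
\]
Since $q\ge4$, we have $\mu>3/2$. Also $q\ge(n/2-1)ab\ge(1-2/n)b^2>b^2/4$. Therefore $b<2\mu-3$ and $f\ge3b+9$. If $q\ge10$, we conclude by Propositions \ref{pFree} and \ref{pCriterion}(a).

If $q\le9$, then $\rho=2$. Write $\cM'$ in terms of the pair $(\cO(j),\cO(j+2))$, with multiplicities $u\le v$. Since $\rk I=1$, we find $v-u=2k\pm1$, and $K=15v-3u$. For $n=6$ reflections preserve the parity of $u+v$. So the reduced pair is $(1,2)$, and Lemma \ref{ln6}(1) applies.

\emph{The case $\rho=1$.} Write $\cM'$ in terms of two consecutive line bundles. After transposing for the first kind, $\cH$ is the standard bundle on $N_3(u,v)$, and $\rk I=1$ gives $k=v-u\pm1$. If $q\le9$, Lemmas \ref{lq1} to \ref{lq9} apply. Let $q\ge10$, so that $v\ge4$ and the action on the base is generically free. Proposition \ref{pCriterion}(a) settles the following cases.
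\begin{itemize}
\item $k\ge2$. Then $u<v$ and $K-k\ge3v+1$, so $f\ge6v+2\ge3v+9$.
\item $k=1$ and $u=v-2$. Then $3\nmid m$ by (\ref{eMod}), and $f=3v+5$.
\item $k=1$, $u=v$ and $3\nmid v$. Then $3\nmid m$, and $f=3v-1\ge v+7$.
\end{itemize}
There remains the case $k=1$, $u=v$, $3\mid v$, $v\ge6$. The bundles $\cH$ and $\Hom(V,B)$ have the same type and rank, so $Y\approx\PP(\Hom(V,B))$. By (\ref{ePeel}) we get a Grassmann model $\PP(\cH')$ over $N_3(v,v-3)$, with $f=6v+8$. For $v\ge9$ we have $q\ge45$, and Proposition \ref{pCriterion}(a) applies. For $v=6$ we use Lemma \ref{lq9}.
\end{proof}

\begin{lemma}\label{lLarge}
Let $Y\approx N(V;a,b)$ as in Proposition \ref{pStep}(1), with $n\ge39$. Then $Y/G$ is rational.
\end{lemma}

\begin{proof}
Let $(a,b)$ be reduced, and write $V=V_1\oplus V_2$ as in Lemma \ref{lMarkov}, with dimensions $n_1$ and $n_2$. Since $n_1>n/2+1$, we have
\[
n_1ab-a^2-b^2>ab-a^2\ge0 .
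\]
So $N(V_1;a,b)$ is defined. As $n_1\ge21$, the group $G$ acts on it generically freely by Proposition \ref{pFree}. Now $Y$ is birationally a vector bundle over it, of rank $abn_2\ge12b\ge3b+9$. Apply Proposition \ref{pCriterion}(c).
\end{proof}

\begin{proposition}\label{pCaseOne}
If the process ends in case (1) and $m\ge8$, then $Y/G$ is rational.
\end{proposition}

\begin{proof}
By Lemma \ref{lLarge} we may assume $\rho\le5$. Use the pairs of Lemma \ref{lMarkov}(1). The condition $\rk I=1$ shows that $Y$ is one of
\begin{gather*}
N_3(d,d+1),\quad m=d(d+1)/2,\ d\ge4;\\
N_6(s,s+1),\quad m=2s(s+1),\ s\ge2;\\
N_{15}(a,2a\pm1),\quad m=(25a^2\pm11a)/2 .
\end{gather*}

Let $(F_0,F_1)$ be any of the four pairs in that lemma. Then $F_0^\vee\otimes F_1$ is globally generated. If $q(a,b)>0$ and the rank is at least $2$, the cokernel of a general map $F_0^a\to F_1^b$ is therefore a simple vector bundle. These bundles form a complete family parametrized by $N(V;a,b)$, and so do their duals. To obtain $V^\vee$ in place of $V$, we work on the dual plane.

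We apply Lemma \ref{lGaeta} to the duals, using $\chi(\Omega(j))=j^2-1$ and $\chi(T_{\PP^2}(j))=(j+2)(j+4)$. This gives the following presentations for the triad $(\cO,\cO(1),\cO(2))$, valid when the first entry is negative and the last is positive.
\[
\begin{array}{c|l|l|l}
 & \text{space} & \text{pair} & \text{presentation}\\ \hline
\mathrm{A} & N_3(d,2d-1) & (\cO,\cO(1)) & (-3,\ 8-d,\ 2d-6)\\
\mathrm{B} & N_6(s,5s-1) & (\cO,\cO(2)) & (-s-1,\ 3,\ 5s-3)\\
\mathrm{C} & N_6(3,8) & (\cO,\cO(2)) & (-6,\ 8,\ 3)\\
\mathrm{D} & N_{15}(a,2a+1) & (\cO,T_{\PP^2}(1)) & (3-4a,\ 6a-9,\ a+8)\\
\mathrm{E} & N_{15}(a,15a-b) & (\cO,T_{\PP^2}(1)) & (-6a,\ b,\ 35a-3b)\\
\mathrm{F} & N_{15}(a,15a-b) & (\Omega(-1),\cO) & (-b,\ 3b-8a,\ 21a-3b)
\end{array}
\]
We feed these into Proposition \ref{pStep}. Each resulting model can be checked against $2m=q+1+f$. We call a model \emph{good} if $q\ge10$ and $f\ge M-1+\tau$. Propositions \ref{pFree} and \ref{pCriterion}(a) then apply. Unless stated otherwise, the inequality we verify is $f\ge3b+9$ for the reduced pair $(a,b)$.

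\emph{Step 1: the spaces $N_3(d,d+1)\approx N_3(d,2d-1)$.} We use row A.

For $d=4$ the base is $N=N_3(3,4)\approx\Sym^6(\PP^2)$, with $k=2$ and $K=6$. Over $\CC(N)^G$ we have $[B]=0$ and $[\cH]=\pm[U]$. So $Y\approx N\times\PP^2\times\Af^6$ by Lemma \ref{lFlorence}. The stabilizer $P\subset G$ of a point of $\PP^2$ is a special rational group of dimension $6$. Hence $Y/G$ is birational to $N/P\times\Af^6$, and so to $N$, which is rational.

For $d=5$ and $d=6$ use Lemmas \ref{lq9} and \ref{lq5}. For $d=7$ and $d=8$ we get $N_{15}(1,8)$ and $N_6(3,10)$.

For $d\ge9$ the Kronecker part is $(d-8,2d-6)$, with $q=d^2-26d+44$. If $d\le24$, it decomposes into the bundles with dimension vectors $(0,1)$, $(1,3)$, $(3,8)$, $(8,21)$. These have $6$, $15$, $39$, $102$ sections. We obtain:
\[
\begin{array}{c|l|c|c}
d & \text{base} & k & K\\ \hline
9\le d\le17 & N_6(3,18-d) & d-8 & 3d-9\\
19\le d\le22 & N_{15}(3,46-2d) & d-18 & 6d-21\\
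d\ge25 & N_3(d-8,2d-6) & 3 & 9d-12
\end{array}
\]
For $d=18,23,24$ we get $N_{15}(3,10)$, $N_{39}(3,5)$, $N_{102}(3,2)$; the last two fall under Lemma \ref{lLarge}.

The models in the table are good, except for $d=9$ and $d=17$. The case $d=17$ is Lemma \ref{ln6}(2). For $d=9$ we have $Y\approx\PP(\cH)$ with $K=18$ over $N_6(3,9)$, where the action is generically free. Choose $W\in\{U,U^\vee\}$ with the central character of $V$. Then $A\otimes W$ is admissible of rank $9$, and Lemma \ref{lFlorence} gives
\[
Y\approx\PP(A\otimes W)\times\Af^9\approx\Gr(9,W\otimes V)\times\Af^9 .
\]
The module $W\otimes V$ has irreducible summands of dimensions $15$ and $3$. Projecting to the first gives $Y\approx N_{15}(1,6)\times\Af^{36}$, and Proposition \ref{pCriterion}(c) applies.

\emph{Step 2: the spaces $N_6(s,s+1)\approx N_6(s,5s-1)$.} We use row B.

For $s\le6$ the base is $N_3(3,s+1)$ with its standard bundle, $K=6s-3$ and $K-k=s$. For $s=2,5$ use Lemma \ref{lq9}, and for $s=6$ use Lemma \ref{lq5}. For $s=3,4$ the reduced pair is $(3,4)$ and $f\ge36$, so the model is good. For $s=7$ and $s=8$ we get $N_{39}(1,32)$ and $N_{15}(3,37)$.

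For $s\ge9$, Proposition \ref{pStep}(3) gives the presentation
\[
\Omega(1)^3\oplus\cO^{s-8}\to\cO(2)^{5s-3}.
\]
Its Kronecker part has $q=4s^2-212s+71$. If $s\le52$, it decomposes into the bundles with dimension vectors $(0,1)$, $(1,6)$, $(6,35)$. The spaces of maps from $\Omega(1)$ to these have dimensions $15$, $87$, $507$. We obtain $N_{87}(3,37)$ for $s=45$, and otherwise:
\[
\begin{array}{c|l|c|c}
s & \text{base} & k & K\\ \hline
9\le s\le44 & N_{15}(3,45-s) & s-8 & 6s-9\\
46\le s\le52 & N_{87}(3,262-5s) & s-45 & 30s-51\\
s\ge53 & N_6(s-8,5s-3) & 3 & 72s-21
\end{array}
\]
All these models are good. In the first row the reduced pair has $b\le s$, and $f\ge5s-1$. The cases $s=7$ and $s=45$ fall under Lemma \ref{lLarge}.

\emph{Step 3: the spaces $N_{15}(a,2a\pm1)$ with $a\ge2$.} For the plus sign, row D gives a model over $N_3(4a-3,6a-9)$ with
\[
q=20a^2-30a-9\ge11,\qquad f=(a+8)(5a+1).
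\]
It is good.

For the minus sign we use row F. If $a/2<b<8a/3$, its Kronecker part is $(8a-3b)(1,3)+(6b-3a)(0,1)$. This gives a model over $N_6(b,6b-3a)\approx N_6(b,3a)$ with $k=8a-3b$ and $K-k=a$.

For $b=2a-1$ we get $f=a(2a+3)$, and the reduced pair is $(2a-1,3a)$. This model is good for $a\ge5$. It is also good for $a=4$, where $m=178$ is prime to $3$ and $f=44\ge19$. For $N_{15}(2,3)$ and $N_{15}(3,5)$ we transpose first and take $(a,b)=(3,2)$ and $(5,3)$. The reduced pairs are then $(2,3)$ and $(3,3)$, with $f=54$ and $f=155$. Both models are good.

\emph{Step 4: the remaining spaces.} The space $N_{15}(1,1)$ belongs to $m=7$. After reflection, we are left with $N_6(3,8)$ and with $N_{15}(a,b)$ for $(a,b)=(1,3)$, $(1,7)$, $(3,8)$, $(3,10)$.

For $N_6(3,8)$ we have $m=36$. Row C gives a model over $N_3(6,8)$ with $k=3$ and $K=12$. Here $q=44$, $M=18$ and $f=27$, so it is good.

For the other four, row E gives models over $N_3(6a,b)$ with $k=35a-3b$ and $K-k=a$. For $(1,3)$ use Lemma \ref{lq9}. For $(1,7)$ we have $m=28$, the base is $N_3(6,7)$, and $f=14=7+7$, so the model is good. For $(3,8)$ and $(3,10)$ the reduced pairs are $(6,8)$ and $(10,12)$, with $f=243$ and $f=225$. These models are good as well.
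\end{proof}

\begin{theorem}\label{tMain}
For every $m\ge7$ the moduli space $\Sym^m(\PP^2)/\PGL_3(\CC)$ of $m$ unordered points in the plane is rational.
\end{theorem}

\begin{proof}
For $m=7$ this is Katsylo's theorem \cite{Ka94}, \cite[\S 2.2.4]{Boe}. For $m\ge8$ it follows from Propositions \ref{pCaseTwo} and \ref{pCaseOne}.
\end{proof}

\begin{remark}
Association of point sets \cite{DO} commutes with permutations of the points. So the moduli space of $m$ unordered points in $\PP^{m-4}$ is also rational for $m\ge7$.
\end{remark}

\begin{remark}\label{rSix}
For $m=6$ we have $Y\approx N_3(3,4)$. Row A gives the presentation $(-3,5,0)$, which leads back to $N_3(3,5)\approx N_3(3,4)$. No fibration arises, and our argument says nothing about this case. Nor does it extend as it stands to points in $\PP^r$ for general $r$, since it depends on the resolution of ideal sheaves by two-term complexes.
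\end{remark}

\end{document}
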